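\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Distance sets below the Falconer threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $d \geq 4$, a compact subset of $\mathbb{R}^d$ of Hausdorff dimension $\lfloor d/2 \rfloor -1$ is constructed whose distance set has Hausdorff dimension zero, and this is shown to be optimal. For even $d \geq 6$ and all $\alpha \leq \frac d2 - \frac{4}{d+2}$, the least possible dimension of the distance set of an $\alpha$-dimensional set is determined. It equals $\max\{0, \alpha+1-d/2\}$, and not the value $2\alpha/d$ suggested by Falconer's lattice examples.
\end{abstract}

\maketitle

\section{Introduction}

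The distance set of $E \subseteq \mathbb{R}^d$ is $\Delta(E) = \{ |x-y| : x,y \in E\}$. Falconer \cite{falconer} asked how small $\Delta(E)$ can be when the Hausdorff dimension of $E$ is given. In terms of dimension, the problem is to find
\[ D_d(\alpha) := \inf \left\{ \dim \Delta(E) : E \subseteq \mathbb{R}^d \text{ Borel}, \ \dim E \geq \alpha \right\}. \]
The conjecture that $\Delta(E)$ has positive measure when $\dim E > d/2$ was recently settled in \cite{openai}, so that $D_d(\alpha)=1$ for $\alpha > d/2$. This work concerns the remaining range $0<\alpha \leq d/2$. There, Falconer's examples, built from the integer lattice, give
\begin{equation} \label{lattice} D_d(\alpha) \leq \frac{2\alpha}{d}. \end{equation}
This matches the exponent $2/d$ in the Erd\H{o}s distinct distances problem and it predicts the correct threshold $d/2$, so equality in \eqref{lattice} is the natural guess.

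The classical lower bounds come from the decay rate $\beta(\alpha, S^{d-1})$ of the $L^2$ spherical averages of Fourier transforms of $\alpha$-dimensional measures, or from the related fractal Strichartz inequalities for the wave equation (see \cite{mattila, rogers, harris, duzhang}). For $d \geq 4$ it is known that
\begin{equation} \label{known} D_d(\alpha) \geq \left\lbrace
\begin{array}{ll}
\alpha - \frac{d-1}{2} & \text{(Falconer \cite{falconer})} \\[2pt]
\alpha + \beta(\alpha, S^{d-1}) - (d-1) & \text{(Mattila \cite{mattila})} \\[2pt]
\frac{2d+1}{d+1}\alpha - (d-1) & \text{(Du, Ou, Ren and Zhang \cite{dorz}).}
\end{array} \right. \end{equation}
At $\alpha = d/2$ the last bound is due to Shmerkin and Wang \cite{shmerkinwang}. Since $\beta(\alpha,S^{d-1}) \leq \alpha$, all three are trivial for $\alpha \leq \frac{d-1}{2}$, whatever the true decay rate turns out to be.

Let
\[ \Phi_d(\alpha) := \max\left\{ 0, 1 - \frac{d-2\alpha}{m} \right\}, \qquad m := \begin{cases} 2 & \text{if $d$ is even} \\ 3 & \text{if $d$ is odd.} \end{cases} \]
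In Section~\ref{examples}, compact sets will be constructed which give
\begin{equation} \label{upper} D_d(\alpha) \leq \Phi_d(\alpha), \quad 0 < \alpha < d/2. \end{equation}
Hence \eqref{lattice} is strict for every $d \geq 4$ and every $\alpha \in (0,d/2)$. For instance, there is a one-dimensional compact set in $\mathbb{R}^4$ with a zero-dimensional distance set.

Most of the work lies in showing that the new examples are optimal. In Section~\ref{lowerbounds} it will be proved that, for all $d \geq 2$,
\begin{equation} \label{threshold} \dim E > \lfloor d/2 \rfloor -1 \quad \Longrightarrow \quad \dim \Delta(E) >0, \end{equation}
which is sharp by \eqref{upper}, and that
\begin{equation} \label{lower} D_d(\alpha) \geq \min\left\{ \Phi_d(\alpha), 1 - \frac{m}{\lceil d/2 \rceil +1} \right\}, \quad \lceil d/2 \rceil -1 < \alpha \leq d/2, \quad d \geq 6. \end{equation}
Together, \eqref{upper} and \eqref{lower} give the exact value
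\begin{equation} \label{exact} D_d(\alpha) = \max\left\{0, \alpha + 1 - \frac d2 \right\}, \quad 0 < \alpha \leq \frac d2 - \frac{4}{d+2}, \quad d \geq 6 \text{ even}. \end{equation}
For odd $d$ they give $D_d(\alpha) = \Phi_d(\alpha)$ when $\alpha \leq \frac{d-3}{2}$, and when $\frac{d-1}{2} < \alpha \leq \frac d2 - \frac{9}{d+3}$. The second interval is nonempty for $d \geq 17$. The other values of $D_d(\alpha)$ are not determined here. In particular this includes $\alpha$ close to $d/2$, the range $1<\alpha \leq 2$ for $d=4$, and the range $\frac{d-3}{2} < \alpha \leq \frac{d-1}{2}$ for odd $d$.

The examples start from Lenz's observation \cite{erdos} that two concentric spheres in orthogonal subspaces are at a constant distance from each other. Most pairs of pieces of a set cannot be in this position at once. But after the pieces have been flattened, each pair can be put in this position at a scale of its own, which is enough for Hausdorff dimension. Separate scales have been used in a similar way for non-Euclidean norms, see \cite{bishop, altaf}.

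The lower bound \eqref{lower} is proved by a multiscale argument, in the spirit of \cite{keleti, shmerkinwang}. The positions of $x$ at scale $R^{-\sigma}$ and of $y$ at scale $R^{-p}$ affect $|x-y|^2$ at scale $R^{-p-\sigma}$ through a dot product. Section~\ref{projections} estimates this effect by Kaufman's argument \cite{kaufman} and the planar Furstenberg set theorem of Ren and Wang \cite{renwang}. The estimates for all pairs $(p,\sigma)$ are then combined by Mann's theorem on sumsets \cite{mann}. The theorem of Ren and Wang was combined with an addition theorem for scales by Zhao and Zhao \cite{zhao}, in their work on Fourier decay over the paraboloid in $\mathbb{R}^3$. The additional difficulty here is that the set can concentrate near subspaces, which may change with the scale. The proofs do not use \cite{openai}.

\subsection{Notation}
Throughout, $n = \lceil d/2 \rceil$ and $l = \lfloor d/2 \rfloor$, so that $m = 2n-d+2$. For a measure $\mu$, let $c_\alpha(\mu) = \sup_{x,r} r^{-\alpha}\mu(B(x,r))$. Hausdorff content is denoted by $\mathcal{H}^s_\infty$, and $\Pi_V$ is the orthogonal projection onto $V$.

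Powers $R^{-r}$ are rounded to powers of 2. For a point $z$, let $[z]_r$ be the dyadic cube of side $R^{-r}$ containing $z$, and let $z_{(r)}$ be its lower corner. The rescaled position $z^{(r)} = R^r(z-z_{(r)})$ is called the digit of $z$ at depth $r$. For a subspace $V$, $[V]_r$ means $[\Pi_V]_r$.

\section{Coarse dimension} \label{coarse}

To avoid repeated pigeonholing, the counting will be done with Hrushovski's coarse dimension \cite{hrushovski} (see also \cite{bays}). It behaves like Shannon entropy divided by $\log R$, but is attached to individual points.

Fix a sequence of powers of two $R \to \infty$, and a nonprincipal ultrafilter on it. Points, sets and subspaces may all depend on $R$. Limits are taken along the ultrafilter, and a statement is said to hold if it holds for a set of $R$ in the ultrafilter. An \emph{object} is a vector of fixed length with integer entries of size $R^{O(1)}$. Cubes $[z]_r$ with $z$ bounded, and tuples of objects, are regarded as objects. Fix finitely many finite sets of integer vectors, called the data. A set of integer vectors is \emph{definable} if it is given, for all $R$, by a single first-order formula of arithmetic in $R$ and the data. There are countably many definable sets, and they are closed under Boolean operations, projections and counting. Two objects have the same \emph{type} if they lie in the same definable sets. Let
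\[ \kappa(a \mid b) = \inf_{Y} \lim \log_R \# \{ a' : (a',b) \in Y \}, \]
where $Y$ ranges over definable sets containing $(a,b)$. The object $b$ \emph{determines} $a$ if $\kappa(a \mid b)=0$. A choice of dyadic scale has $O(\log R)$ possible values, so it has $\kappa=0$.

\begin{lemma} \label{calculus} Let $a,b,c$ be objects.
\begin{enumerate}
\item $\kappa(a \mid b,c) \leq \kappa(a \mid b)$, and $\kappa(a,b \mid c) = \kappa(a \mid b,c) + \kappa(b \mid c)$.
\item Any nonempty set $S$ of vectors of fixed length and size $R^{O(1)}$ contains an object $s$ with $\kappa(s) \geq \lim \log_R \# S$.
\item There is $a'$ such that $(a',b)$ has the type of $(a,b)$ and $\kappa(a' \mid b,c) = \kappa(a \mid b)$.
\item If $a'$ has the type of $a$, then there is $b'$ such that $(a',b')$ has the type of $(a,b)$.
\end{enumerate}
\end{lemma}

\begin{proof} In (1), only the inequality $\geq$ in the chain rule needs an argument. Let $Y \ni (a,b,c)$ be definable and let $r < \kappa(a \mid b,c)$ be rational. The set of pairs $(b',c')$ over which $Y$ has at least $R^r$ elements is definable and contains $(b,c)$. So $Y$ has at least $R^{r+\kappa(b \mid c) - o(1)}$ elements over $c$.

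Each of (2)--(4) asks for an object satisfying countably many conditions. Any finitely many can be satisfied. In (2) and (3) this is because a set is not covered by finitely many sets whose cardinalities have smaller exponents, and in (4) it is because projections of definable sets are definable. It then suffices to satisfy the first $N(R)$ conditions, where $N(R) \to \infty$ slowly. \end{proof}

By (1), the quantity $I(a:b \mid c) = \kappa(a \mid c) - \kappa(a \mid b,c)$ obeys the usual rules for mutual information. Iterating (3) gives \emph{independent copies} $a_0=a, a_1, \dotsc, a_k$ of $a$ over $b$. This means that each $(a_i,b)$ has the type of $(a,b)$, and $\kappa(a_0, \dotsc, a_k \mid b) = (k+1)\kappa(a \mid b)$. The base $R$ of the logarithms and scales may be replaced by any fixed positive power of $R$.

Subspaces $V,V'$ of $\mathbb{R}^d$ will be identified if $\lVert \Pi_V - \Pi_{V'} \rVert \leq R^{-\epsilon}$ for some fixed $\epsilon>0$. Each principal angle between two subspaces is either $R^{-o(1)}$ or at most $R^{-\epsilon}$. The intersection and the sum are formed after a perturbation which makes the angles of the second kind zero. This is ordinary linear algebra over an ordered field, namely the numbers of size at most $R^{o(1)}$ modulo those bounded by a negative power of $R$.

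The next proposition measures the branching of a point at each depth, modulo a subspace. Let $z \in \mathbb{R}^d$ be bounded, let $\mathcal{B}$ be an object, and define
\[ F_h(\sigma,V) = h^{-1} \kappa\big( [\Pi_{V^\perp} z^{(\sigma)}]_h \bigm| [z]_\sigma, [V]_h, \mathcal{B} \big), \quad 0 \leq \sigma \leq 1. \]

\begin{proposition} \label{tangent} As $h \to 0$, $F_h(\sigma,V)$ converges in $L^1(d\sigma)$ to a function $f_\sigma(V)$. The limit is unchanged by further conditioning on an object $A_h$, not depending on $\sigma$, with $\kappa(A_h) = O(h)$. For any $V$ and $W$, the following hold for a.e.~$\sigma$:
\begin{gather}
\notag f_\sigma(0) = \frac{d}{d\sigma} \kappa([z]_\sigma \mid \mathcal{B}), \qquad f_\sigma(\mathbb{R}^d)=0, \\
\notag 0 \leq f_\sigma(W) - f_\sigma(V) \leq \dim (V/W) \quad \text{if } W \subseteq V, \\
\label{submodular} f_\sigma(V \cap W) + f_\sigma(V+W) \leq f_\sigma(V) + f_\sigma(W).
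\end{gather}
Suppose that an object $A$, together with $([z]_\sigma, [V]_h, \mathcal{B})$, determines $[\Pi_{V^\perp} z^{(\sigma)}]_h$ for all small $h$ and all $\sigma \in [\sigma_1+h, \sigma_2-h]$. Then
\begin{equation} \label{star} \int_{\sigma_1}^{\sigma_2} f_\sigma(V) \, d\sigma \leq I\big(A : [z]_{\sigma_2} \bigm| [z]_{\sigma_1}, \mathcal{B}\big). \end{equation}
\end{proposition}

\begin{proof} The object $\mathcal{B}$ will be omitted. By the chain rule, any object $A$ satisfies
\begin{equation} \label{telescope} h^{-1} \int_{\sigma_1}^{\sigma_2-h} I(A : [z]_{\sigma+h} \mid [z]_\sigma) \, d\sigma \leq I(A : [z]_{\sigma_2} \mid [z]_{\sigma_1}) \leq \kappa(A). \end{equation}
Applied to $(A_h,[V]_h)$, this shows that conditioning on $A_h$ changes $F_h$ by $O(h)$ in $L^1$. Applied to $(A,[V]_h)$, it gives \eqref{star} for every weak limit point $f$ of the bounded functions $F_h$. Taking $A = ([\Pi_{V^\perp} z^{(\sigma)}]_h, [V]_h)$ in \eqref{star} then gives
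\[ h^{-1} \int_\sigma^{\sigma+h} f \leq F_h(\sigma,V) + h^{-1} I([V]_h : [z]_{\sigma+h} \mid [z]_\sigma). \]
The left side tends to $f$ in $L^1$, and the last term tends to zero in $L^1$. Hence $(f-F_h)_+ \to 0$ in $L^1$ for every weak limit point $f$. It follows that there is only one such point, and that the convergence is in $L^1$.

For \eqref{submodular}, condition on all four subspaces to accuracy $R^{-h}$. The digits modulo $V$ and modulo $W$ together determine the digit modulo $V \cap W$, and each of them determines the digit modulo $V+W$. So \eqref{submodular} follows from Lemma~\ref{calculus}(1), as do the remaining properties. \end{proof}

\section{A projection inequality} \label{projections}

A family $\mathcal{P}$ of dyadic $\delta$-squares is a $(\delta,s,C)$-set if each ball of radius $r \geq \delta$ meets at most $Cr^s \#\mathcal{P}$ of them. A dyadic $\delta$-tube is the union of the lines whose slope and intercept lie in a dyadic $\delta$-square, with slopes in $[-1,1]$. Families of tubes are identified with families of squares in this way.

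\begin{theorem}[{\cite[Theorem~4.1]{renwang}}] \label{furstenberg} Let $b \in (0,1]$, $\tau \in (0,2]$ and $\epsilon>0$. There exists $\eta>0$ such that the following holds for small $\delta$. Let $\mathcal{P}$ be a $(\delta,\tau,\delta^{-\eta})$-set of squares in $[0,1]^2$. For each $P \in \mathcal{P}$, let $\mathcal{T}(P)$ be a $(\delta,b,\delta^{-\eta})$-set of $\sim M$ tubes meeting $P$. Then
\[ \# \bigcup_{P \in \mathcal{P}} \mathcal{T}(P) \gtrsim_\epsilon \delta^{-\min\left\{\tau, \frac{\tau+b}{2}, 1\right\}+\epsilon} M. \]
\end{theorem}

In this section $o_\eta(1)$ tends to zero with $\eta$, at a rate depending only on the numerical parameters. The statements remain true, with the same proofs, if every $\kappa$ and $I$ is conditioned on a fixed object.

\begin{lemma} \label{planar} Let $b, \lambda \in (0,1]$. Let $z \in \mathbb{R}^2$ be bounded, let $\theta$ be a unit vector, let $\pi = z \cdot \theta$, and let $X$ be an object determining $[\theta]_1$. Suppose that $I(X : [z]_1) \leq \eta$, and that
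\[ \kappa([\theta]_r \mid [z]_1) \geq br - \eta, \qquad \kappa([z]_r \mid [\pi]_1, X) \geq \lambda r - \eta, \qquad 0 \leq r \leq 1. \]
Then $\kappa([\pi]_1 \mid X) \geq \min\{1, \lambda+b\} - o_\eta(1)$. \end{lemma}

\begin{proof} Assume first that $\kappa([z]_r) \geq \tau r - \eta$ for all $r \leq 1$. Let $P = [z]_1$. Let $T$ be the dyadic $R^{-1}$-tube containing the line through $z$ with normal $\theta$, interchanging the coordinates if necessary. Let $T_r$ be the corresponding $R^{-r}$-tube, where $r$ runs over a finite $\eta$-net. By the definition of $\kappa$, there is a definable set of incident pairs, containing $(P,T)$, with the following properties:
\begin{itemize}
\item it involves at most $R^{\kappa(T)+\eta}$ tubes;
\item each $R^{-r}$-square contains at most $R^{\kappa(P \mid [z]_r)+\eta}$ of its squares;
\item each square is paired with at most $R^{\kappa(T \mid P, T_r)+\eta}$ tubes in any $R^{-r}$-tube.
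\end{itemize}
Let $M$ be the number of tubes paired with $P$, and keep only the squares for which this number lies in the same dyadic range. Then $M \geq R^{\kappa(T \mid P)-\eta}$, and at least $R^{\kappa(P)-\eta}$ squares remain. So the hypotheses of Theorem~\ref{furstenberg} hold with constants $R^{O(\eta)}$, and
\[ \kappa(T) \geq \kappa(T \mid P) + \min\left\{\tau, \tfrac{\tau+b}{2},1\right\} - o_\eta(1). \]
Here $\kappa(T) = \kappa([\theta]_1) + \kappa([\pi]_1 \mid [\theta]_1)$ and $\kappa(T \mid P) \geq \kappa([\theta]_1) - \eta$. Conditioning on $X$ costs at most another $\eta$. Applying this with $R^r$ in place of $R$ gives
\begin{equation} \label{rw} \kappa([\pi]_r \mid X) \geq r\min\left\{\tau, \tfrac{\tau+b}{2},1\right\} - o_\eta(1). \end{equation}
The error is uniform in $r \leq 1$, since the inequality is trivial for small $r$.

Now suppose that $\kappa([\pi]_r \mid X) \geq sr - o_\eta(1)$ for all $r$, which is true for $s=0$. Then
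\[ \kappa([z]_r) \geq \kappa([\pi]_r \mid X) + \kappa([z]_r \mid [\pi]_1, X) \geq (s+\lambda)r - o_\eta(1). \]
By \eqref{rw}, $s$ can be replaced by $\min\{s+\lambda, (s+\lambda+b)/2, 1\}$. The iterates of this map converge to $\min\{1,\lambda+b\}$. \end{proof}

A slab of width $\delta$ is the $\delta$-neighbourhood of an affine hyperplane. Slabs are regarded as objects by rounding their coefficients.

\begin{proposition} \label{projection} Let $k \geq 1$, $t \in [0,1)$ and $b \in (0,1]$. Let $u \in \mathbb{R}^k$ and $Z \in \mathbb{R}^{k+1}$ be bounded, let $\pi = Z \cdot (u,1)$, and let $X$ be an object determining $[u]_1$. Suppose that for $0 \leq r \leq 1$:
\begin{enumerate}
\item $\kappa([\pi]_1 \mid [\pi]_r, X) \leq t(1-r)+\eta$;
\item $I(X:S) \geq br - \eta$ for every slab $S$ of width $R^{-r}$ containing $u$;
\item $I(X : [Z]_1) \leq \eta$.
\end{enumerate}
Then
\[ \kappa([Z]_1 \mid [\pi]_1, X) \leq o_\eta(1) + \begin{cases} 0 & \text{if } b>t \\ kt-b & \text{if } b \leq t. \end{cases} \]
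\end{proposition}

\begin{proof} Inside $\kappa$ and $I$, write $Z$ and $\pi$ for $[Z]_1$ and $[\pi]_1$.

Suppose that $b>t$. Let $Z'$ be an independent copy of $Z$ over $(\pi,X)$, and define $r \in [0,1]$ by $|Z-Z'| + R^{-1} = R^{-r+o(1)}$. Since $|(Z-Z') \cdot (u,1)| \lesssim R^{-1}$, the pair $(Z,Z')$ determines a slab of width $R^{r-1+o(1)}$ containing $u$. Hence
\begin{align*} b(1-r) - \eta &\leq I(X : Z,Z') \\
&\leq \eta + \kappa(Z' \mid Z) - \kappa(Z' \mid Z,X) \\
&\leq \eta + \kappa(Z \mid [Z]_r) - \kappa(Z \mid \pi,X) \\
&\leq 3\eta + t(1-r), \end{align*}
where the last step uses (3) and (1). So $1-r = O(\eta)$, and
\[ \kappa(Z \mid \pi,X) = \kappa(Z' \mid Z,X) \leq (k+1)(1-r) = O(\eta). \]

Suppose that $b \leq t$. Let $X, X_1, \dotsc, X_{k-1}$ be independent copies of $X$ over $Z$, with corresponding $u_i$ and $\pi_i$. By (3), each of these $k$ objects has mutual information at most $\eta$ with the tuple consisting of $Z$ and the others. By Lemma~\ref{calculus}(4), the copies satisfy (2). So each of $u,u_1, \dotsc, u_{k-1}$ has distance at least $R^{-O(\eta)}$ from the affine span of the others. Let $\mathcal{C} = (X_i,\pi_i)_{1 \leq i<k}$. By (1) with $r=0$,
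\begin{equation} \label{slicing} \kappa(Z \mid \pi,X) \leq \kappa(Z \mid \pi,X,\mathcal{C}) + (k-1)t + O(\eta). \end{equation}

The object $\mathcal{C}$ confines $Z$, up to an error $R^{-1+O(\eta)}$, to a 2-plane orthogonal to all the $(u_i,1)$. The projection of $(u,1)$ to this plane has length at least $R^{-O(\eta)}$. Let $\theta$ be its direction. Together with $\mathcal{C}$, the cube $[\theta]_r$ determines a slab of width $R^{-r+O(\eta)}$ containing $u$. Hence $\kappa([\theta]_r \mid Z,\mathcal{C}) \geq br - O(\eta)$, by (2).

Fix $\epsilon \in (0,1-t)$, let $\lambda = t-b+\epsilon$, and let $\phi(r) = \kappa(Z \mid [Z]_r, \pi, X, \mathcal{C})$. Suppose that $\phi(0) \geq \lambda+\epsilon$, and let $r_0$ maximise $\phi(r) - \lambda(1-r)$ over $[0,1]$. Then $1-r_0 \geq \epsilon/(k+1)$, and
\[ \kappa([Z]_r \mid [Z]_{r_0}, \pi, X, \mathcal{C}) = \phi(r_0)-\phi(r) \geq \lambda(r-r_0), \quad r_0 \leq r \leq 1. \]
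Condition on $([Z]_{r_0}, \mathcal{C})$, rescale the plane by $R^{r_0}$, and apply Lemma~\ref{planar} with $R^{1-r_0}$ in place of $R$. This gives
\[ \kappa(\pi \mid [Z]_{r_0}, X, \mathcal{C}) \geq (t+\epsilon)(1-r_0) - o_\eta(1), \]
which contradicts (1) if $\eta$ is small. Therefore $\phi(0) \leq t-b+2\epsilon$ for small $\eta$, and the result follows from \eqref{slicing}. \end{proof}

\section{Addition of scales} \label{addition}

The finite form of Mann's theorem (\cite{mann}, \cite[Chapter~I]{halberstam}) is as follows. If $A,B$ are sets of non-negative integers containing 0, if $\theta \leq 1$, and if $\#(A \cap [1,q]) + \#(B \cap [1,q]) \geq \theta q$ for $q=1, \dotsc, L$, then $\#((A+B) \cap [1,L]) \geq \theta L$. By passing to a fine grid, the same statement holds for finite unions of closed intervals in $[0,\infty)$ containing 0, with Lebesgue measure on $[0,q]$ in place of cardinality. The following version for functions will be needed (cf.~\cite{zhao}).

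\begin{lemma} \label{sumset} Let $c \in [0,1)$, and let $\lambda, \nu, \psi : [0,L] \to [0,1]$ be measurable. Suppose that $\int_0^q \lambda \geq (1-c)q$ and $\int_0^q \nu >0$ for all $q \in (0,L]$, and that
\[ \psi(p+\sigma) \geq \min\{1, \lambda(p)+\nu(\sigma)\} \]
for a.e.~$(p,\sigma)$ with $p+\sigma \leq L$ and $\lambda(p)\nu(\sigma)>0$. Then for some $r \in [0,L]$,
\[ \int_0^L (1-\psi) + \int_0^r \nu \leq cr. \]
\end{lemma}

\begin{proof} The functions will first be replaced by sets. Divide $[0,L]$ into $N$ equal intervals $J$. Let $\lambda_J$ be the largest number such that $\lambda \geq \lambda_J$ on a proportion at least $1-\epsilon$ of $J$, and define $\nu_J$ likewise. For fixed $\epsilon$, these step functions converge a.e.~to $\lambda$ and $\nu$ as $N \to \infty$. If $\lambda_J \nu_{J'}>0$, then $\psi \geq \min\{1,\lambda_J+\nu_{J'}\}$ a.e.~on $J+J'$, except within $2\epsilon L/N$ of the endpoints.

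Take $M$ much larger than $N$. In each $J$ with $\lambda_J>0$, keep the points $q$ for which the fractional part of $Mq$ is at most $\lambda_J$, and let $A$ be the closure of the resulting set. Define $B$ from $\nu$ in the same way. Choosing $\epsilon \to 0$ and $N,M \to \infty$ suitably gives a sequence of pairs $A,B$ such that $\chi_A \to \lambda$ and $\chi_B \to \nu$ weakly, and
\begin{equation} \label{sumbound} |(A+B) \cap [0,L]| \leq \int_0^L \psi + o(1). \end{equation}

Fix $\gamma \in (0,1-c)$. Let $a$ minimise $|A \cap [0,q]| - \gamma q$ over $q \in [0,L]$, and let $b = \min B$. Then $a,b \to 0$, $a \in A$, and $|A \cap [a,a+q]| \geq \gamma q$ for $q \leq L-a$. Consider the greatest convex minorant of $q \mapsto |B \cap [0,q]|$ on $[b,L-a]$. If $[q_0,q_1]$ is a maximal interval on which it has constant slope $s$, then $q_0 \in B$, and $|B \cap [q_0,q]| \geq s(q-q_0)$ for $q \in [q_0,q_1]$. By Mann's theorem,
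\[ |(A+B) \cap [a+q_0,a+q_1]| \geq \min\{1,\gamma+s\}(q_1-q_0). \]
Choose $r \in [b,L-a]$ so that the slopes are at most $1-\gamma$ to the left of $r$ and at least $1-\gamma$ to the right. Summing over the intervals gives
\[ |(A+B) \cap [0,L]| \geq \gamma(r-b) + |B \cap [0,r]| + L-a-r. \]
The lemma follows from \eqref{sumbound}, by passing to a subsequence along which $r$ converges, and then doing the same as $\gamma \to 1-c$. \end{proof}

\section{Lower bounds for distance sets} \label{lowerbounds}

This section proves \eqref{threshold} and \eqref{lower}. The first of these uses only Lemma~\ref{calculus}.

\begin{theorem} \label{positive} Let $d \geq 2$. If $E \subseteq \mathbb{R}^d$ is a Borel set with $\dim E > l-1$, then $\dim \Delta(E)>0$. \end{theorem}

\begin{theorem} \label{main} Let $d \geq 6$ and $n-1 < \alpha \leq d/2$. If $E \subseteq \mathbb{R}^d$ is a Borel set with $\dim E \geq \alpha$, then
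\[ \dim \Delta(E) \geq \min\left\{ 1 - \frac{d-2\alpha}{m}, 1- \frac{m}{n+1} \right\}. \]
\end{theorem}

\subsection{Reduction to a pair of points}
Suppose that $0<\alpha < \dim E$ and $\dim \Delta(E) < c<1$. By Frostman's lemma, $E$ carries a compactly supported probability measure $\mu$ with $c_\alpha(\mu)<\infty$. Cover the squared distances by small dyadic intervals and pigeonhole their lengths. This gives a sequence $R \to \infty$, and unions $D$ of at most $R^c$ dyadic intervals of length $R^{-1}$, such that
\[ (\mu \times \mu)\{ (x,y) : |x-y|^2 \in D\} \gtrsim (\log R)^{-2}. \]
By pigeonholing again, there are families $\mathcal{Q}_1, \mathcal{Q}_2$ of dyadic $R^{-1}$-cubes, with each cube in $\mathcal{Q}_i$ of mass $\sim w_i$, such that at least $R^{-o(1)}(w_1w_2)^{-1}$ pairs in $\mathcal{Q}_1 \times \mathcal{Q}_2$ realise a squared distance in $D$. Take $D, \mathcal{Q}_1, \mathcal{Q}_2$ as the data. Choose one of these pairs by Lemma~\ref{calculus}(2), let $x,y$ be the corners of its cubes, and let $\rho = |x-y|^2$.

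The family $\mathcal{Q}_i$ has $O(w_i^{-1})$ cubes, and $O(R^{-\alpha r}w_i^{-1})$ of them lie in any cube of side $R^{-r}$. Hence
\begin{equation} \label{pair} I(x:y)=0, \qquad \kappa([x]_r) \geq \alpha r, \qquad \kappa([y]_r) \geq \alpha r \qquad (0 \leq r \leq 1), \end{equation}
and $\kappa([\rho]_1) \leq c$. It follows from \eqref{pair} that $|x-y| = R^{-o(1)}$.

\begin{proof}[Proof of Theorem~\ref{positive}] Take $\alpha > l-1$. If $\dim \Delta(E)=0$, then the sequence can be chosen so that $D$ has $R^{o(1)}$ intervals, and so $\kappa([\rho]_1)=0$. Let $y_0, \dotsc, y_{l+1}$ be independent copies of $y$ over $(x,[\rho]_1)$. They lie within $O(R^{-1})$ of a sphere centred at $x$.

Each $y_i$ has distance $R^{-o(1)}$ from the affine span of the previous ones. To see this, suppose that the first failure is at $y_i$, with distance at most $R^{-2\epsilon}$ where $\epsilon<1/2$. Then $y_i$ is within $R^{-\epsilon}$ of a point, or of a sphere of dimension at most $l-1$, which is determined by $x$ and the previous copies. By independence this gives $\kappa([y]_\epsilon) \leq (l-1)\epsilon$, contradicting \eqref{pair}.

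The same argument applies to independent copies $x_0, \dotsc, x_{l+1}$ of $x$ over $(y_0, \dotsc, y_{l+1}, [\rho]_1)$. All the numbers $|x_j-y_i|^2$ equal $\rho + O(R^{-1})$, so
\[ (x_j-x_0) \cdot (y_i-y_0) = O(R^{-1}). \]
This gives two orthogonal subspaces of dimension $l+1$, which is impossible since $2l+2>d$. \end{proof}

For the rest of the section, assume that $\alpha > n-1$. Let $Q$ be the largest minimiser of $\kappa([\rho]_q) - cq$ on $[0,1]$. Then $Q>0$. Replace $R$ by $R^Q$, and round $x$ and $y$ accordingly. Then \eqref{pair} still holds, and the function $t(q) = \frac{d}{dq} \kappa([\rho]_q) \in [0,1]$ satisfies
\begin{equation} \label{terminal} \int_q^1 t \leq c(1-q), \quad 0 \leq q \leq 1. \end{equation}

Let $f_\sigma(V)$ be the function from Proposition~\ref{tangent} for $z=x$, with $\mathcal{B}$ empty. Let $g_p(V)$ be the function for $z=y$ and $\mathcal{B} = (x,[\rho]_1)$, evaluated at $V^\perp$. Thus $f$ measures $x$ modulo $V$, whereas $g$ measures the projection of $y$ onto $V$ when $x$ and the distance are known. For $W \subseteq V$ write
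\[ f_\sigma(V/W) = f_\sigma(W) - f_\sigma(V), \qquad g_p(V/W) = g_p(V) - g_p(W). \]
Both lie in $[0,\dim(V/W)]$ and are additive along chains of subspaces. By \eqref{pair} and \eqref{terminal},
\begin{equation} \label{total} 2\alpha \leq \kappa(x) + \kappa([\rho]_1) + \kappa(y \mid x,[\rho]_1) \leq c + \int_0^1 \left( f_\sigma(\mathbb{R}^d/0) + g_{1-\sigma}(\mathbb{R}^d/0) \right) d\sigma. \end{equation}

Let $y_0 = y, y_1, \dotsc, y_n$ be independent copies of $y$ over $x$. Let $L_i$ be the line spanned by $x-y_i$, and let $U = L_0 + \dotsb + L_n$. Since $\alpha>n-1$, each $y_i$ has distance $R^{-o(1)}$ from the affine span of the previous ones, by \eqref{pair}. Hence $\dim U \in \{n,n+1\}$. Moreover, almost everywhere,
\begin{equation} \label{normal} g_p(L_0) = 0, \qquad f_\sigma(L_i^\perp) \leq t(\sigma) \quad (0 \leq i \leq n). \end{equation}
The first holds because, inside the cube $[y]_p$, the sphere through $y$ centred at $x$ is within $R^{-2p+o(1)}$ of a translate of $L_0^\perp$. For the same reason, the second follows from \eqref{star} with $A = (y_i, [|x-y_i|^2]_{\sigma_2})$, for which the right side of \eqref{star} is at most $\int_{\sigma_1}^{\sigma_2} t$.

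Any family of non-negative measurable functions has an essential infimum, which is the infimum of a countable subfamily. For $W \subsetneq V$, let $b_\sigma(V/W)$ be the essential infimum of the functions $f_\sigma(V/H)$, over all hyperplanes $H$ of $V$ containing $W$. Let $\theta_i(\sigma)$ be the essential infimum of the functions $f_\sigma(H)$, over all hyperplanes $H$ of $\mathbb{R}^d$ not containing $L_i$. By Lemma~\ref{calculus}(4), the functions $\theta_i$ agree almost everywhere, and they will be denoted by $\theta$.

Fix a countable family $\mathcal{L}$ of subspaces which contains $0$, $\mathbb{R}^d$ and all $L_i$ and $L_i^\perp$, is closed under sums and intersections, and contains enough hyperplanes to realise each $\theta_i$ and each $b(V/W)$ with $V,W \in \mathcal{L}$. Subspaces will be taken from $\mathcal{L}$ unless stated otherwise. After discarding a null set of depths, the properties above hold for all of them simultaneously.

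\subsection{The inequality for a pair of scales}

\begin{proposition} \label{local} For a.e.~$(p,\sigma)$ with $p+\sigma<1$ and $t := t(p+\sigma)<1$, the following holds. If $W \subsetneq V$ and $b := b_\sigma(V/W)>0$, then
\[ g_p(V/W) \leq \begin{cases} 0 & \text{if } b>t \\ t \dim(V/W) - b & \text{if } b \leq t. \end{cases} \]
\end{proposition}

\begin{proof} Let $q = p+\sigma$, $u = x^{(\sigma)}$, $w = y^{(p)}$ and $G = |x_{(\sigma)} - y|^2$. Then
\begin{equation} \label{expansion} \rho = |x-y_{(p)}|^2 - |x_{(\sigma)}-y_{(p)}|^2 + G - 2R^{-q} u \cdot w. \end{equation}
Let the subscripts $1,2,3$ denote components in $W$, $V \cap W^\perp$ and $V^\perp$ respectively. Let $A_h$ record an orthonormal basis adapted to these subspaces, to accuracy $R^{-h}$. Put $Y_p = ([y]_p, [G]_{p+\sigma})$. For fixed $\sigma$, each $Y_p$ determines those with smaller $p$. Since $I(x:y)=0$ and $\kappa(A_h) = O(h)$, telescoping as in \eqref{telescope} shows that
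\begin{equation} \label{independent} I(y,A_h : [x]_{\sigma+h} \mid [x]_\sigma) = o(h), \qquad I(x,A_h : Y_{p+h} \mid Y_p, [x]_\sigma) = o(h), \end{equation}
in $L^1(dp \, d\sigma)$. Pass to a sequence $h \to 0$ along which \eqref{independent} and the limits in Proposition~\ref{tangent} hold almost everywhere. Fix such a point $(p,\sigma)$, where $\sigma$ is also a Lebesgue point of $f(V)$ and $b(V/W)$, and $q$ is a Lebesgue point of $t$.

Proposition~\ref{projection} will be applied with $R^h$ in place of $R$, conditionally on
\[ \mathcal{A} = \left( A_h, [x]_\sigma, [u_3]_h, Y_p, [w_1]_h \right). \]
Take $X=x$, with $u_2$ as the direction, and
\[ Z = \left( w_2, \ u_3 \cdot w_3 - \tfrac12 G^{(q)} \right), \qquad \pi = Z \cdot (u_2,1). \]
By \eqref{expansion}, if $x$ and $\mathcal{A}$ are known then $[\pi]_r$ and $[\rho]_{q+r}$ determine each other, for $0 \leq r \leq h$. This gives hypothesis (1), with $\eta \to 0$ as $h \to 0$. Hypothesis (3) follows from the second part of \eqref{independent}. Indeed, $(\mathcal{A}, Y_{p+h})$ determines $[Z]_h$, and conditioning on a function of either argument does not increase mutual information.

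For (2), let $S \subseteq V \cap W^\perp$ be a slab of width $R^{-r}$ containing $u_2$, where $r \leq h$. Let $H$ be the sum of $W$ and the hyperplane of $V \cap W^\perp$ parallel to $S$. It need not belong to $\mathcal{L}$. The object $(\mathcal{A},S)$ determines $u$ modulo $H$ to accuracy $R^{-r}$, and modulo $V$ to accuracy $R^{-h}$. By \eqref{star} and the first part of \eqref{independent},
\begin{align*} \int_\sigma^{\sigma+r} f(H) + \int_{\sigma+r}^{\sigma+h} f(V) &\leq I(\mathcal{A},S : [x]_{\sigma+h} \mid [x]_\sigma) \\
&\leq h f_\sigma(V) + o(h) + I(x:S \mid \mathcal{A}). \end{align*}
Since $f(H) \geq f(V) + b(V/W)$ almost everywhere, this gives $I(x:S \mid \mathcal{A}) \geq br - o(h)$, uniformly in $S$.

Finally, $([\pi]_h, x, \mathcal{A})$ is determined by $(x, [\rho]_1, [y]_p, [w_1]_h, A_h)$. Hence
\[ \kappa([Z]_h \mid [\pi]_h, x, \mathcal{A}) \geq h g_p(V/W) - o(h), \]
and the result follows from Proposition~\ref{projection} as $h \to 0$. \end{proof}

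The next step replaces $b_\sigma$ by the average branching per dimension. For fixed $\sigma$, call $V/W$ \emph{spanned} if $V \neq W$ and $b_\sigma(V/W)>0$. If $V/W$ is spanned and $W \subseteq W' \subsetneq V$, then $V/W'$ is spanned. Removing one hyperplane at a time gives the following.
\begin{equation} \label{descent} \begin{gathered} \text{For $W \subseteq V$ and $\eta>0$, there is $V'$ with $W \subseteq V' \subseteq V$ and $f_\sigma(V/V')<\eta$,} \\ \text{such that either $V'=W$ or $V'/W$ is spanned.} \end{gathered} \end{equation}

\begin{lemma} \label{algebra} Let $(p,\sigma)$ and $t$ be as in Proposition~\ref{local}. If $\nu>0$ and $f_\sigma(V/W) > \nu \dim(V/W)$, then there is $V'$ with $W \subsetneq V' \subseteq V$ and
\[ g_p(V'/W) \leq (t-\nu)_+ \dim(V'/W). \]
\end{lemma}

\begin{proof} If $b_\sigma(V'/W)>t$ for some $V' \subseteq V$, then $g_p(V'/W)=0$ and there is nothing more to prove. Assume that there is no such $V'$. By \eqref{descent}, it may also be assumed that $V/W$ is spanned.

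Let $\eta>0$. Since $b_\sigma(V/W) \leq t$, there is a hyperplane $H$ of $V$ containing $W$ with $f_\sigma(V/H)<t+\eta/2$. Applying \eqref{descent} to $H$ gives $V' \subsetneq V$ with $f_\sigma(V/V') < t+\eta$, where $V'=W$ or $V'/W$ is spanned. Repeating this gives a chain from $W$ to $V$, in which every step is spanned and has $f_\sigma < t+\eta$. Refine it to a maximal chain with spanned steps.

Consider a step $V''/W''$ of the refined chain. Every hyperplane $H$ of $V''$ containing $W''$ has $f_\sigma(H/W'')=0$, since otherwise \eqref{descent} would give a further refinement. Hence $b_\sigma(V''/W'') = f_\sigma(V''/W'') < t+\eta$. In either case of Proposition~\ref{local},
\[ g_p(V''/W'') + f_\sigma(V''/W'') \leq t \dim(V''/W'') + \eta. \]
Summing over the steps and letting $\eta \to 0$ proves the lemma with $V'=V$. \end{proof}

\subsection{Summation over scales}
Let $V_0 \subsetneq V_1$ and $k = \dim(V_1/V_0)$. For $0 \leq i \leq k$, let
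\[ \varphi_\sigma(i) = \inf\{ f_\sigma(V) : V_0 \subseteq V \subseteq V_1, \ \dim(V/V_0) = i \}. \]
Let $-\nu_j(\sigma)$ be the slope on $[j-1,j]$ of the greatest convex minorant of $\varphi_\sigma$. The functions $\nu_j$ will be called the \emph{slopes} of $V_1/V_0$. They satisfy
\[ 1 \geq \nu_1 \geq \dotsb \geq \nu_k \geq 0, \qquad \sum_j \nu_j(\sigma) = f_\sigma(V_1/V_0), \]
and they are all positive if $V_1/V_0$ is spanned. Comparing $\varphi_\sigma$ with its minorant at the right endpoint of a linear piece shows that
\begin{equation} \label{slopebound} \nu_j(\sigma) \leq \max_{i \geq j} \left( \varphi_\sigma(i-1) - \varphi_\sigma(i) \right). \end{equation}

\begin{proposition} \label{summation} Let $0 \leq s_0 < s_1 \leq 1$. Then
\[ \int_{s_0}^{s_1} \left( f_\sigma(V_1/V_0) + g_{1-\sigma}(V_1/V_0) \right) d\sigma \leq \sum_{j=1}^k M_j, \]
where $M_j \leq s_1-s_0$ for every $j$. If $\nu_j \leq t$ a.e.~on $[s_0,s_1]$, and $\int_{s_0}^{s_0+\eta} \nu_j>0$ for some $\eta \leq s_1-s_0$, then also $M_j \leq c(1-s_0)+\eta$. \end{proposition}

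\begin{proof} Let $m_j(p)$ be the essential infimum of $(t(p+\sigma) - \nu_j(\sigma))_+$ over those $\sigma \in [s_0,s_1]$ with $p+\sigma<1$, $t(p+\sigma)<1$ and $\nu_j(\sigma)>0$. Let $m_j(p)=1$ if this set is null. Then $m_1 \leq \dotsb \leq m_k \leq 1$. It will be shown that
\begin{equation} \label{layers} g_p(V_1/V_0) \leq \sum_j m_j(p) \quad \text{for a.e.~$p$.} \end{equation}

Let $V_0 \subseteq W \subsetneq V_1$ with $\dim(W/V_0) = j-1$, and let $0<\nu < \nu' < \nu_j(\sigma)$. Choose $V$ between $V_0$ and $V_1$ which minimises $f_\sigma(V) + \nu' \dim V$ up to a small error $\epsilon$. Then $\dim(V/V_0) \geq j$, so $V \not\subseteq W$. By \eqref{submodular},
\begin{align*} f_\sigma((V+W)/W) \geq f_\sigma(V/(V \cap W)) &\geq \nu' \dim(V/(V \cap W)) - \epsilon \\ &> \nu \dim((V+W)/W). \end{align*}
So Lemma~\ref{algebra} applies. Choosing $\sigma$ and $\nu$ nearly optimally gives, for any $\epsilon'>0$, a subspace $W'$ with $W \subsetneq W' \subseteq V_1$ and
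\[ g_p(W'/W) \leq (m_j(p)+\epsilon')\dim(W'/W). \]
If $m_j(p)=1$ then this holds trivially. Starting from $W=V_0$ and iterating proves \eqref{layers}, because the $m_j$ increase with $j$.

Take $M_j = \int_{s_0}^{s_1} (\nu_j(\sigma) + m_j(1-\sigma)) \, d\sigma$. The bound for $M_j$ is trivial if $\nu_j$ vanishes a.e.~on $[s_0,s_1]$. Otherwise let $s'$ be the left endpoint of its essential support in $[s_0,s_1]$. By \eqref{terminal}, Lemma~\ref{sumset} applies on $[0,s_1-s']$ to
\[ \lambda(q) = 1-t(1-q), \qquad \nu(q) = \nu_j(s'+q), \qquad \psi(q) = 1-m_j(1-s'-q). \]
Hence there is $r \in [s',s_1]$ with
\[ M_j \leq (s'-s_0) + c(r-s') + \int_r^{s_1} \nu_j. \]
This is at most $s_1-s_0$. If $\nu_j \leq t$, then the last integral is at most $c(1-r)$ by \eqref{terminal}, which gives the second bound. \end{proof}

\begin{proof}[Proof of Theorem~\ref{main}] By continuity it may be assumed that $\dim E > \alpha$. With $c$ as above and $\gamma = 1-c$, it suffices to show that
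\begin{equation} \label{aim} 2\alpha \leq d - m\gamma \quad \text{whenever} \quad \gamma \geq \frac{m}{n+1}. \end{equation}
Let $s \in [0,1]$ be maximal such that $\theta=0$ a.e.~on $[0,s]$. At the depths before $s$, the digit of $x$ nearly lies in a hyperplane transverse to $x-y$. Split the integral in \eqref{total} as $J_0+J_1$, corresponding to $[0,s]$ and $[s,1]$.

First it will be shown that
\begin{equation} \label{late} J_1 \leq (1-s)(d - \gamma \dim U). \end{equation}
Assume that $s<1$, and let $\eta>0$ be small. If $\theta(\sigma)>0$, then \eqref{descent} gives $V$ with $f_\sigma(V)<\theta(\sigma)$, where $V=0$ or $V/0$ is spanned. For a.e.~such $\sigma$, the definition of $\theta$ forces $V$ to contain every $L_i$. Since $\mathcal{L}$ is countable, there is a single $V \supseteq U$ such that $V/0$ is spanned for a set of $\sigma \in [s,s+\eta]$ of positive measure. All the slopes of $V/0$ are positive on this set.

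A subspace $W \subseteq V$ with $\dim W > \dim V - \dim U$ meets $U$ nontrivially, so $W \not\subseteq L_i^\perp$ for some $i$. By \eqref{submodular} and \eqref{normal}, the hyperplane $W \cap L_i^\perp$ of $W$ satisfies
\[ f_\sigma(W \cap L_i^\perp) \leq f_\sigma(W) + t(\sigma). \]
By \eqref{slopebound}, the last $\dim U$ slopes of $V/0$ are therefore bounded by $t$. Applying Proposition~\ref{summation} on $[s,1]$ to $V/0$ and to $\mathbb{R}^d/V$, and letting $\eta \to 0$, gives \eqref{late}.

If $s=0$, then \eqref{total} and \eqref{late} give $2\alpha \leq d+1 - (n+1)\gamma$. This implies \eqref{aim}, since
\[ (n+1-m)\gamma \geq \frac{m(n+1-m)}{n+1} \geq 1 \quad \text{for } d \geq 6. \]

Assume now that $s>0$. Then $\dim U = n+1$. For otherwise $x$ is within $R^{-\epsilon}$ of the affine span of the $y_i$, for some $\epsilon \in (0,s)$. Since $I(x : y_0, \dotsc, y_n) = 0$, \eqref{star} gives $f_\sigma(U)=0$ for a.e.~$\sigma<\epsilon$. At these depths there are hyperplanes $H \not\supseteq L_0$ with $f_\sigma(H)$ arbitrarily small. By \eqref{submodular}, $f_\sigma(U \cap H)$ is also small, and so $f_\sigma(0) \leq \dim(U \cap H) = n-1$. This contradicts \eqref{pair}.

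Let $\nu_1, \dotsc, \nu_{d-1}$ be the slopes of $\mathbb{R}^d/L_0$. For a.e.~$\sigma<s$ and any $\eta>0$, there is a hyperplane $H \not\supseteq L_0$ with $f_\sigma(H)<\eta$. Applying \eqref{submodular} to $H$ and $L_0$ gives $f_\sigma(L_0/0)=0$, so that $\sum_j \nu_j(\sigma) = f_\sigma(0)$. By \eqref{pair}, this sum has average at least $\alpha>n-1$ on every interval $[0,r]$ with $r \leq s$. Hence
\begin{equation} \label{start} \int_0^r \nu_j >0 \quad \text{for all $r \in (0,s]$ and $j \leq n$.} \end{equation}

Next let $W \supseteq L_0$ with $\dim(W/L_0) \geq d-n$. Then $\dim(W \cap H) > \dim U^\perp$, so $W \cap H \not\subseteq L_i^\perp$ for some $i$. The subspace
\[ W' = (W \cap H \cap L_i^\perp) + L_0 \]
is a hyperplane of $W$ containing $L_0$, and $f_\sigma(W') \leq f_\sigma(W) + \eta + t(\sigma)$ by \eqref{submodular} and \eqref{normal}. By \eqref{slopebound},
\begin{equation} \label{small} \nu_j \leq t \quad \text{a.e.~on $[0,s]$, for $j \geq d-n$.} \end{equation}

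There are $2n-d+1 = m-1$ indices satisfying both \eqref{start} and \eqref{small}, and $d-m$ others. By \eqref{normal}, $g_p(L_0/0) = 0$, so the step $L_0/0$ contributes nothing to $J_0$. Proposition~\ref{summation} on $[0,s]$ therefore gives
\[ J_0 \leq (m-1)c + (d-m)s. \]
Combining this with \eqref{total} and \eqref{late} yields
\begin{align*} 2\alpha &\leq mc + (d-m)s + (1-s)(d-(n+1)\gamma) \\
&= d - m\gamma + (1-s)(m - (n+1)\gamma) \\
&\leq d-m\gamma. \end{align*}
This is \eqref{aim}, and the theorem follows. \end{proof}

\section{Sets with small distance sets} \label{examples}

This section proves \eqref{upper}, and is independent of Sections~\ref{coarse}--\ref{lowerbounds}.

\begin{theorem} \label{construction} Let $d \geq 2$ and $0<\alpha<d/2$. There is a compact set $E \subseteq \mathbb{R}^d$ with $\dim E \geq \alpha$ and $\dim \Delta(E) \leq \Phi_d(\alpha)$. In particular, for $d \geq 4$ there is a compact set of dimension $\lfloor d/2 \rfloor -1$ whose distance set has dimension zero. \end{theorem}

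The following observation will be used to control Frostman constants. Suppose that $\mu_N \to \mu$ weakly, that the supports are uniformly bounded, and that $\sup_N c_{\alpha'}(\mu_N) < \infty$ for some $\alpha'>\alpha$. Then
\begin{equation} \label{semicontinuity} \limsup_{N \to \infty} c_\alpha(\mu_N) \leq c_\alpha(\mu). \end{equation}
Indeed, small balls are controlled by the exponent $\alpha'$, and the remaining closed balls by weak convergence and compactness.

\begin{proposition} \label{step} Let $0<\alpha<d/2$, $\Phi_d(\alpha)<c<1$ and $\epsilon>0$, and let $B,B'$ be disjoint closed balls. Let $\mu$ be a probability measure with a continuous density, supported in a bounded open set $O$, with $c_\alpha(\mu)<C$. Then there is another pair $(\widetilde{\mu},\widetilde{O})$ with these properties and the same $C$, such that the closure $K$ of $\widetilde{O}$ lies in $O$, and
\[ \mathcal{H}^c_\infty \left\{ |x-y|^2 : x \in K \cap B, \ y \in K \cap B' \right\} < \epsilon. \]
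\end{proposition}

\begin{proof} Write $x = (x',x'',x_0)$ with $x',x'' \in \mathbb{R}^l$. The coordinate $x_0 \in \mathbb{R}$, and every term involving it, is present only if $d$ is odd. The measure will be modified finitely many times. Each modification will be close enough in the weak topology that, after renormalising the mass, the strict inequality $c_\alpha<C$ is preserved.

By a partition of unity, write $\mu = \mu_1+\mu_2$, where the $\mu_i$ have continuous densities $h_i$, $\supp \mu_1$ misses $B'$, and $\supp \mu_2$ misses $B$. Define the $n$-dimensional planes
\[ P_b = \{ x'' = b\}, \qquad P'_a = \{ x' = a \}, \qquad a,b \in M^{-1}\mathbb{Z}^l. \]
Replace $\mu_1$ and $\mu_2$ by the Riemann sums
\[ M^{-l} \sum_b h_1 \, \mathcal{H}^n|_{P_b}, \qquad M^{-l} \sum_a h_2 \, \mathcal{H}^n|_{P'_a}. \]
These have $c_n$ bounded uniformly in $M$, and $n>\alpha$, so \eqref{semicontinuity} applies. Fix a large $M$. Only finitely many planes carry mass. The pairs $(P_b,P'_a)$ of such planes will now be treated one at a time. This will only change the densities on the planes, so no new pairs are created.

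For $x \in P_b$ and $y \in P'_a$,
\begin{equation} \label{lenz} |x-y|^2 = |x'-a|^2 + |y''-b|^2 + (x_0-y_0)^2. \end{equation}
First multiply the two densities by continuous cutoffs with values in $[0,1]$, which vanish near the null sets $\{x'=a\} \subseteq P_b$ and $\{y''=b\} \subseteq P'_a$ and remove very little mass. Fix $c'$ with $\Phi_d(\alpha)<c'<c$. Let $N$ be a large integer and let $\delta = N^{-2/c'}$. For $j=1,2$, let $\phi_j \geq 0$ be a continuous function on $\mathbb{R}$ with period $N^{-j}$ and mean 1, supported within $\delta$ of $N^{-j}\mathbb{Z}$, with $\phi_j \lesssim (N^j\delta)^{-1}$. Considering the ranges $r \leq \delta$, $\delta \leq r \leq N^{-j}$ and $r \geq N^{-j}$ separately gives
\begin{equation} \label{comb} \int_u^{u+r} \phi_j \lesssim r^{jc'/2}, \quad u \in \mathbb{R}, \quad 0<r \lesssim 1. \end{equation}
Multiply the densities on $P_b$ and $P_a'$ by
\[ \phi_2(|x'-a|^2)\phi_1(x_0) \quad \text{and} \quad \phi_2(|y''-b|^2)\phi_1(y_0), \]
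respectively.

Because of the cutoffs, the functions $|x'-a|^2$ and $x_0$ can be completed to local coordinates near each point of the support in $P_b$, and similarly in $P'_a$. Hence the new measures converge weakly to the previous one as $N \to \infty$. By \eqref{comb}, they have $c_{\alpha'}$ bounded uniformly in $N$, where $\alpha' = l-1+c'$ for even $d$ and $\alpha' = l-1+3c'/2$ for odd $d$. In both cases
\[ \alpha' = \frac{d - m(1-c')}{2} > \alpha, \]
so \eqref{semicontinuity} applies again.

By \eqref{lenz}, the squared distances between the two new supports lie within $O(\delta)$ of a bounded subset of $N^{-2}\mathbb{Z}$. Their $c$-dimensional content is $O(N^2\delta^c) = O(\delta^{c-c'})$, which is arbitrarily small for large $N$. Fix such an $N$ and pass to the next pair of planes. Later steps only shrink the supports, so this bound is retained.

When all pairs have been treated, the squared distances between $\supp \mu_1$ and $\supp \mu_2$ are contained in an open set of $c$-dimensional content less than $\epsilon$. By compactness, a sufficiently small neighbourhood $\widetilde{O}$ of $\supp(\mu_1+\mu_2)$ has the required properties. Let $\widetilde{\mu}$ be the convolution of $\mu_1+\mu_2$ with a narrow continuous probability density. This does not increase $c_\alpha$. \end{proof}

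\begin{proof}[Proof of Theorem~\ref{construction}] Enumerate all quadruples $(B,B',c,\epsilon)$ as in Proposition~\ref{step} with rational parameters. Starting from any compactly supported probability measure with a continuous density, apply the proposition to each quadruple in turn. Let $E$ be the intersection of the resulting nested compact sets $K$. A weak limit point of the measures is a probability measure on $E$ with $c_\alpha<\infty$, so $\dim E \geq \alpha$.

For each pair $B,B'$, the set of squared distances between $E \cap B$ and $E \cap B'$ has zero $c$-dimensional content for every $c>\Phi_d(\alpha)$. Every nonzero distance in $E$ arises from one of these countably many pairs, and therefore $\dim \Delta(E) \leq \Phi_d(\alpha)$. Finally $\Phi_d(l-1)=0$, and $E$ can be replaced by a compact subset of dimension exactly $\alpha$, since it has positive $\alpha$-dimensional Hausdorff measure. This gives the last statement. \end{proof}

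\end{document}
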